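\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathscr F}
\newcommand{\G}{\mathscr G}
\newcommand{\K}{\mathscr K}
\newcommand{\I}{\mathbf 1}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\e}{{\rm e}}
\newcommand{\vv}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\Av}{Av}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Optimal CLT rate for mixing random fields]{The optimal rate in the multivariate central limit theorem for mixing random fields}
\author{Claude}
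\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that vector-valued additive functionals of a stationary random field on $\Z^d$ or $\R^d$ satisfy the Berry--Esseen theorem over convex sets at the rate of the independent case, the inverse square root of the volume. We assume a moment of order $p>3$, a non-degenerate limiting covariance and a sufficiently fast polynomial rate of strong mixing. Approximately local functionals of mixing fields are allowed, and the window may be a dilate of any convex body or bounded Lipschitz domain. The proof bounds the concentration of the functional by the square root of the same quantity for a difference of two translated windows, and iterates this bound indefinitely. We deduce a local limit theorem for integer-valued mixing fields, and the optimal rate for infinite systems of SDEs with bounded measurable drifts.
\end{abstract}

\maketitle

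\section{Introduction and main results}

For a sum of $n$ i.i.d.\ random vectors with third moments, the error in the central limit theorem (CLT) is $O(n^{-1/2})$, uniformly over convex sets \cite{Saz}. For dependent systems the available rates are usually worse. Bao and Hao \cite{BH} obtained the rate $t^{-1/4+\vv}$ for time averages of SDEs with H\"older or piecewise continuous drifts, building on the martingale method of Shirikyan \cite{Sh}. The irregularity of the drift enters their argument through an ergodicity estimate. The loss in the rate occurs afterwards, in the passage from ergodicity to the limit theorem. The underlying question is therefore a general one: does loss of memory, by itself, give the rate of the independent case?

For scalar sequences, the optimal rate has been obtained for Harris chains \cite{Bo1}, for bounded uniformly mixing variables \cite{Rio}, and for functionals of independent variables \cite{Ji,Ji2}. Under exponential strong mixing, Tikhomirov's bound \cite{Ti} contains a logarithmic factor, whose removal is recorded as an unsolved problem in \cite{LS}.

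Our concern is with vector observables of systems extended in space, such as Gibbs measures and infinite systems of SDEs, where there are no regeneration times. The CLT for strongly mixing fields is classical \cite{Bo2}. The bounds of Takahata \cite{Ta} and of Guyon and Richardson \cite{GR} in the Kolmogorov distance lose a power of a logarithm under exponential mixing, and the bounds for polynomial mixing lose a power of the volume. For fields built from independent variables, see \cite{EVW}. The optimal rate is known for dependence of finite range \cite{CS,Fa} and for stabilizing functionals of Poisson processes \cite{SY}. Under mixing assumptions it is also known in Wasserstein distances \cite{LA,HL}. A Wasserstein bound, however, does not prevent the law of the sum from putting too much mass near one particular hypersurface.

In this paper we remove the loss, in every dimension of the parameter space and of the observable. The next three subsections state this result, a local limit theorem, and an application to SDEs with irregular drifts.

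\subsection{CLT for mixing random fields: the optimal rate}

Fix $d,k\ge1$. We consider centred $\R^k$-valued random vectors $X(E)$, indexed by the bounded Borel sets $E\subset\R^d$ and almost surely finitely additive in $E$. We assume \emph{stationarity}: for each $u\in\Z^d$, the families $(X(E+u))_E$ and $(X(E))_E$ have the same finite-dimensional laws. The basic examples are
\[
X(E)=\sum_{u\in E\cap\Z^d}Y_u\qquad\text{and}\qquad X(E)=\int_EY_x\dd x
\]
for a centred stationary field $Y$.

The sets $\square_u=u+[0,1)^d$, $u\in\Z^d$, are called cells. Distances in $\Z^d$ are taken in the maximum norm. For two $\sigma$-fields put
\[
\alpha(\mathscr A,\mathscr B)=\sup\{|\P(A\cap B)-\P(A)\P(B)|:A\in\mathscr A,\ B\in\mathscr B\}.
\]
Our assumption on the field involves constants $p>3$, $\beta\ge0$ and $a,K>0$.

\begin{enumerate}
\item[$({\bf H}_X)$] There are $\sigma$-fields $\F_u$, $u\in\Z^d$, such that, with $\F_U=\bigvee_{u\in U}\F_u$,
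\begin{equation}\label{mix}
\alpha(\F_U,\F_V)\le K|U|^\beta\dist(U,V)^{-a}
\end{equation}
for all disjoint $U,V\subset\Z^d$ with $U$ finite. For all $u\in\Z^d$, Borel $E\subset\square_u$ and $m>0$,
\begin{equation}\label{loc}
\E|X(E)|^p\le K,\qquad
\E\big|X(E)-\E\big[X(E)\,\big|\,\F_{\{v:|v-u|\le m\}}\big]\big|\le Km^{-a}.
\end{equation}
Moreover, $\Sigma:=\sum_{u\in\Z^d}\Cov(X(\square_0),X(\square_u))$ is positive definite.
\end{enumerate}
The field is observed in the dilates of a nonempty bounded Borel set $D\subset\R^d$ with the following property.
\begin{enumerate}
\item[$({\bf H}_D)$] There is $c_D>0$ such that, for all $x\in D$ and $s\in(0,1]$, the set $D\cap B(x,s)$ contains a ball of radius $c_Ds$.
\end{enumerate}

\begin{remark}
For a strongly mixing field, let $\F_u$ be generated by the field in $\square_u$. The second condition in \eqref{loc} is then automatic. At the other extreme the $\F_u$ may be independent, and $X$ itself need not be strongly mixing. The series defining $\Sigma$ converges for large $a$; see \eqref{mom}. Condition $({\bf H}_D)$ holds for convex bodies and for bounded Lipschitz domains.
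\end{remark}

For real $n\ge1$ let $S_n=X(nD)$, and let $Z_n$ be a centred Gaussian vector with covariance $\Gamma_n=\Cov(S_n)$.

\begin{theorem}\label{thm1}
There is a finite $a_0=a_0(d,k,p,\beta)$ with the following property. Assume $({\bf H}_X)$ with $a\ge a_0$, and $({\bf H}_D)$. Then there is a constant $C$ such that
\begin{equation}\label{BE}
\sup_A\big|\P(S_n\in A)-\P(Z_n\in A)\big|\le Cn^{-d/2},\qquad n\ge1,
\end{equation}
where $A$ runs over the convex Borel subsets of $\R^k$.
\end{theorem}

\begin{remark}
(i) The rate cannot be improved. If a coordinate of $S_n$ takes values in a translate of $\Z$, Chebyshev's inequality shows that it has an atom of mass at least $cn^{-d/2}$.

(ii) Every exponential or stretched exponential mixing rate is covered. We do not determine the smallest admissible $a_0$, and we do not treat $p=3$ or arbitrary finite windows.

(iii) With $d=1$ and $X(E)=\int_Ef(Y_t)\dd t$, the theorem gives the rate $t^{-1/2}$ for measurable vector observables of any stationary, exponentially strongly mixing diffusion, under the above moment and covariance conditions. This may be compared with $t^{-1/4+\vv}$ in \cite{BH}. Unlike \cite{BH}, we do not treat a deterministic initial point, since the proof uses stationarity in an essential way.
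\end{remark}

The proof has two main steps. First, mixing implies that the conditional law of the sum over a cube, given the outside, is regular \emph{on average over the location} in $\R^k$. This does not control a prescribed location such as $\partial A$. Second, we average over translates of the window that contain the cube, which randomizes the location. By the Cauchy--Schwarz inequality, the price is the square root of a concentration bound for the difference of two windows. That difference is again constant on a large cube, so the step can be repeated. After $j$ steps the unknown quantity carries the exponent $2^{-j}$, and it disappears as $j\to\infty$.

The second step borrows van der Corput's differencing, the second moment method for occupation densities \cite{Berm}, and the bookkeeping of Moser's iteration.

\subsection{Local limit theorem for integer-valued fields}

Let $(Y_u)_{u\in\Z^d}$ be a stationary integer-valued field. Put $\F_u=\sigma(Y_u)$, $T_U=\sum_{u\in U}Y_u$ for finite $U$, and $X(E)=\sum_{u\in E\cap\Z^d}(Y_u-\E Y_0)$. Arithmetic obstructions are excluded by the following assumption.

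\begin{enumerate}
\item[$({\bf A})$] There is no integer $q\ge2$ such that, for every finite $U$, the residue of $T_U$ modulo $q$ is almost surely a function of $(Y_v)_{v\notin U}$.
\end{enumerate}

\begin{theorem}\label{thm2}
Assume $({\bf H}_X)$ with these $\F_u$ and $a\ge a_0$, together with $({\bf H}_D)$ and $({\bf A})$. Let $m_n$ and $\sigma_n^2$ be the mean and variance of $T_n:=T_{nD\cap\Z^d}$. Then
\[
\lim_{n\to\infty}\ \sup_{x\in\Z}\Big|\sigma_n\P(T_n=x)-\frac1{\sqrt{2\pi}}\,\e^{-(x-m_n)^2/(2\sigma_n^2)}\Big|=0 .
\]
\end{theorem}

\begin{remark}
For independent variables, $({\bf A})$ is Gnedenko's condition that the maximal span is one. In general it excludes a modular form of the rigidity studied in \cite{GP}. It holds if, with positive probability, the conditional law of $Y_0$ given the other variables charges two consecutive integers. Local limit theorems for Gibbs fields go back to Dobrushin and Tirozzi \cite{DT}, whose argument uses the Gibbs specification. Theorem \ref{thm2} needs no specification and no uniform bound on conditional probabilities.
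\end{remark}

\subsection{CLT for interacting SDEs with measurable drifts}

Let $W^u$, $u\in\Z^d$, be independent real Brownian motions, and consider
\begin{equation}\label{SDE}
{\rm d}Y^u_t=\Big(b_0(Y^u_t)+b_1\big((Y_t^{u+v})_{|v|\le1}\big)\Big)\dd t+{\rm d}W^u_t,\qquad Y^u_0=y_0\in\R .
\end{equation}

\begin{enumerate}
\item[$({\bf H}_b)$] The function $b_0$ is bounded and measurable, and $b_1$ is bounded and Lipschitz.
\end{enumerate}

\begin{theorem}\label{thm3}
Assume $({\bf H}_b)$ and $({\bf H}_D)$. Then \eqref{SDE} has a unique strong solution. Fix $t>0$, let $f:\R\to\R^k$ have bounded variation, and put
\[
X(E)=\sum_{u\in E\cap\Z^d}\big(f(Y^u_t)-\E f(Y^0_t)\big).
\]
If the corresponding matrix $\Sigma$ is positive definite, then \eqref{BE} holds.
\end{theorem}

For instance, the coordinates of $f$ may be indicators of intervals. Then $S_n$ is a centred histogram of the particles, and the rate is exact.

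Sections \ref{sec2}, \ref{sec3} and \ref{sec4} contain the proofs of Theorems \ref{thm1}, \ref{thm2} and \ref{thm3}, respectively.

\section{Proof of Theorem \ref{thm1}}\label{sec2}

The letters $N$ and $q$ denote parameters that may be taken as large as we wish. A statement involving them holds once $a$ exceeds a threshold depending only on them and on $d,k,p,\beta$. We use finitely many values, depending only on $d,k,p$, and this determines $a_0$.

The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on these parameters and on $a,K,\Sigma,D$. The norms $\|\cdot\|_1$ and $\|\cdot\|_\infty$ refer to Lebesgue measure on $\R^k$, and $\hat\nu(t)=\int\e^{it\cdot x}\nu({\rm d}x)$. We put
\[
R=n^{d/2},\qquad \delta=\min\{p-3,1\},\qquad \gamma=\delta/7 .
\]

\subsection{Decoupling and smooth test functions}

A \emph{sum over} $U\subset\Z^d$ is a vector $X(E)$ with $E\subset\bigcup_{u\in U}\square_u$.

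\begin{proposition}\label{dec}
Let $m\ge1$, $|U|\le(5m)^{2d}$ and $\dist(U,V)\ge m$. Let $Y$ be a list of at most $q$ sums over $U$, with law $\nu$, and let $T$ be a list of at most $q$ sums over $V$. If $f(y,z)$ is an $\F_V$-measurable real random function, bounded by $1$ and $1$-Lipschitz, then
\[
\Big|\E f(Y,T)-\int\E f(y,T)\,\nu({\rm d}y)\Big|\lesssim m^{-N}.
\]
\end{proposition}

\begin{proof}
Split each sum into the contributions of single cells. Apply \eqref{loc} with radius $m/4$ at $u\in U$, and with radius $\dist(v,U)/4$ at $v\in V$. This replaces $(Y,T)$ by a pair $(Y',T')$, with mean error $O(|U|m^{d-a})$. Now $Y'$ is $\F_{U'}$-measurable and $(T',f)$ is $\F_{V'}$-measurable, where $|U'|\lesssim m^{3d}$ and $\dist(U',V')\ge m/2$.

Outside an event of probability $O(m^{-N})$, the vector $Y'$ lies in the centred ball of radius $m^{2d+N}$. Cut this ball into $O(m^{(2d+2N)qk})$ pieces $P_i$ of diameter at most $m^{-N}$, and replace $y\in P_i$ by a fixed $y_i\in P_i$. By \eqref{mix},
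\[
\big|\Cov\big(\I_{P_i}(Y'),f(y_i,T')\big)\big|\le4\alpha(\F_{U'},\F_{V'})\lesssim m^{3d\beta-a}.
\]
Summing over $i$ proves the claim when $a$ is large.
\end{proof}

We record some consequences. Let $P$ be a monomial of degree at most three, and let $g$ be deterministic, bounded by $1$ and $1$-Lipschitz. Truncating the coordinates of $Y$ at a level $\lambda\ge1$ changes $P(Y)$ by $O(\lambda^{3-p}m^{2dp})$ in mean. Take $\lambda$ to be a large power of $m$, and apply Proposition \ref{dec} with a larger $N$. This gives
\begin{equation}\label{cov}
|\Cov(P(Y),g(T))|\lesssim m^{-N}.
\end{equation}

Among any three points, one is separated from the other two by at least half their diameter. So the same truncation shows that, if $x_1,x_2,x_3$ are coordinates of sums over $\{u_1\},\{u_2\},\{u_3\}$,
\begin{equation}\label{mom}
|\E x_1x_2|\lesssim(1+|u_1-u_2|)^{-N},\qquad
|\E x_1x_2x_3|\lesssim\big(1+\max_{i,j}|u_i-u_j|\big)^{-N}.
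\end{equation}
In particular, a sum over $U$ has second moment $O(|U|)$.

By $({\bf H}_D)$ and the Lebesgue density theorem, $\partial D$ is a null set. Thus only $o(n^d)$ cells lie within any fixed distance of $\partial(nD)$, and \eqref{mom} gives $n^{-d}\Gamma_n\to{\rm vol}(D)\Sigma$. Hence all eigenvalues of $\Gamma_n$ are of order $R^2$ for large $n$.

The next proposition uses a local expansion of the kind familiar from Stein's method; compare \cite{Ti,LA}.

\begin{proposition}\label{smooth}
If $L\ge R^{1-\gamma}$ and $\|\nabla^jf\|_\infty\le L^{-j}$ for $0\le j\le7$, then
\[
|\E f(S_n)-\E f(Z_n)|\lesssim R^{-1}.
\]
\end{proposition}

\begin{proof}
We may assume that $n$ is large, and we drop it from the notation. We first show that, if $\|\nabla^jg\|_\infty\le L^{-j}$ for $0\le j\le3$, then
\begin{equation}\label{stein}
\big|\E[Sg(S)]-\Gamma\,\E\nabla g(S)\big|\lesssim R^2\big(|\E\nabla^2g(S)|+L^{-2-\delta/2}\big).
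\end{equation}

Write $S=\sum_uX_u$ with $X_u=X(nD\cap\square_u)$. There are $O(R^2)$ nonzero terms. Fix $u$, let $m=L^{\delta/(6d)}$, and put
\[
Y_j=\sum_{|v-u|\le jm}X_v,\qquad T_j=S-Y_j\quad(j=1,2,3),\qquad \Upsilon=|Y_1|+|Y_2|+|Y_3|.
\]
The Hessian of $g$ is $\delta$-H\"older with constant $O(L^{-2-\delta})$. Taylor's formula therefore gives
\begin{align*}
g(S)&=g(T_1)+\nabla g(T_2)\cdot Y_1+\nabla^2g(T_3)[Y_1,Y_2-\tfrac12Y_1]+O(L^{-2-\delta}\Upsilon^{2+\delta}),\\
\nabla g(S)&=\nabla g(T_2)+\nabla^2g(T_3)Y_2+O(L^{-2-\delta}\Upsilon^{1+\delta}),\\
\nabla^2g(S)&=\nabla^2g(T_3)+O(L^{-2-\delta}\Upsilon^{\delta}).
\end{align*}
Multiply the first line by $X_u$ and take expectations. The remainder is $O(m^{3d}L^{-2-\delta})=O(L^{-2-\delta/2})$. By \eqref{cov}, each of the other three expectations factorizes up to $O(m^{-N})$, and we choose $N$ so that $m^{-N}\le L^{-3}$.

The first factorized term vanishes, since $\E X_u=0$. By \eqref{mom}, the coefficients $\E[X_u\otimes Y_1]$ and $\E[X_u\otimes Y_1\otimes(Y_2-\frac12Y_1)]$ are bounded, and the former equals $\E[X_u\otimes S]+O(L^{-3})$. The last two lines of the display, together with \eqref{cov} and $\E Y_2=0$, let us replace $\E\nabla g(T_2)$ and $\E\nabla^2g(T_3)$ by $\E\nabla g(S)$ and $\E\nabla^2g(S)$, at cost $O(L^{-2-\delta/2})$. Summing over $u$ gives \eqref{stein}.

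Take $Z$ independent of $S$, and put $g_s(x)=\E\nabla f(\sqrt s\,x+\sqrt{1-s}\,Z)$. Differentiate $\E f(\sqrt s\,S+\sqrt{1-s}\,Z)$ in $s$ and integrate by parts in $Z$. We obtain
\[
\E f(S)-\E f(Z)=\int_0^1\E\big[S\cdot g_s(S)-{\rm tr}(\Gamma\nabla g_s(S))\big]\frac{{\rm d}s}{2\sqrt s}.
\]
Applying \eqref{stein} to the coordinates of $Lg_s$ yields
\begin{equation}\label{interp}
|\E f(S)-\E f(Z)|\lesssim R^2\sup_s|\E\nabla^2g_s(S)|+R^2L^{-3-\delta/2}.
\end{equation}

In particular the left side is $O(R^2L^{-3})$, and this bound uses only four derivatives of $f$. We may thus apply it to the entries of $L^3\nabla^2g_s$:
\[
|\E\nabla^2g_s(S)|\lesssim|\E\nabla^2g_s(Z)|+R^2L^{-6}=s|\E\nabla^3f(Z)|+R^2L^{-6}\lesssim R^{-3}+R^2L^{-6}.
\]
The last step is Gaussian integration by parts, using $|f|\le1$. So \eqref{interp} is $O(R^{-1}+R^4L^{-6}+R^2L^{-3-\delta/2})$. This is $O(R^{-1})$, because $\gamma\le1/6$ and $(1-\gamma)(3+\delta/2)\ge3$.
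\end{proof}

\subsection{The conditional law of the sum over a cube}

For a kernel $\varphi$ on $\R^k$ write $\varphi_L=L^{-k}\varphi(\cdot/L)$. Fix a real even Schwartz function $\varphi$ with $\hat\varphi(t)=1$ for $|t|\le1$ and $\hat\varphi(t)=0$ for $|t|\ge2$. Put
\[
\eta=\varphi-\varphi_2,\qquad \zeta=\varphi_{1/2}-\varphi_4 .
\]
Then $\eta_L=\eta_L*\zeta_L$ and $\int\zeta=0$.

Fix also an even probability density $\kappa\asymp(1+|x|)^{-k-2}$ with $\hat\kappa$ supported in the closed unit ball. To construct it, convolve $(1+|x|)^{-k-2}$ with a nonnegative even Schwartz function having such a spectrum, and normalize. For $0<L\le L'$,
\begin{equation}\label{ker}
\begin{gathered}
\kappa_L*\varphi_L=\kappa_L,\qquad |\varphi_L|+|\eta_L|+|\zeta_L|\lesssim\kappa_L,\\
\kappa_L\lesssim(L'/L)^k\kappa_{L'},\qquad \kappa_L*\kappa_{L'}\lesssim\kappa_{L'}.
\end{gathered}
\end{equation}

Let $r\ge1$ be an integer, and let $Q$ be a cube made of $(3r)^d$ cells. Let $Q^\circ\subset\Z^d$ index its $r^d$ central cells. Define
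\[
\rho=r^{d/2},\qquad \G=\F_{\Z^d\setminus Q^\circ},\qquad \pi=\P\big(X(Q)\in\cdot\,\big|\,\G\big).
\]

\begin{proposition}\label{hole}
For all $L\ge1$,
\[
\E\|\pi*\eta_L\|_1\lesssim L^{-N}+(L/\rho)^N .
\]
\end{proposition}

\begin{proof}
The left side is bounded, so we may assume that $L$ and $\rho/L$ are large. Put $\vv=\min\{\gamma,1/(4d)\}$, and fix an integer $J\ge2N/\vv$. Let $\ell$ be the largest integer such that $\ell\le r/(10J)$ and $\sigma^{1-\vv}\le L$, where $\sigma=\ell^{d/2}$. Then $\sigma\asymp\min\{\rho,L^{1/(1-\vv)}\}$, so
\begin{equation}\label{sig}
L/\sigma\lesssim L/\rho+L^{-\vv}\lesssim1 .
\end{equation}

Choose lattice cubes $U_1,\dots,U_J\subset Q^\circ$ of side $\ell$, at distance at least $3\ell$ from each other and from $\Z^d\setminus Q^\circ$. Put $m=\sqrt\ell$. Let $Y_i$ be the value of $X$ on the cells indexed by $U_i$. Let $G_i$ be its value on the cells indexed by the surrounding layer $\{v:0<\dist(v,U_i)\le m\}$.

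The layer has $O(\ell^{d-1/2})$ points, so
\begin{equation}\label{layer}
\E|G_i|\lesssim\sigma^{1-1/(2d)}\le L\sigma^{-\vv}.
\end{equation}
Let $\nu$ be the common law of the $Y_i$, and let $\nu'$ be the centred Gaussian law with the same covariance. Apply Proposition \ref{smooth}, with the unit cube as $D$, to the functions $h*\zeta_L$ with $|h|\le1$. Since $\int\zeta=0$, we get
\begin{equation}\label{spread}
\|\nu*\zeta_L\|_1\lesssim\|\nu'*\zeta_L\|_1+\sigma^{-1}\lesssim L/\sigma .
\end{equation}

Now $\E\|\pi*\eta_L\|_1=\E f(X(Q))$, where $f=\sgn(\pi*\eta_L)*\eta_L$. This random function is $\G$-measurable, $f=f*\zeta_L$, and $\|\nabla^jf\|_\infty\lesssim L^{-j}$ for $0\le j\le J$. With $\Delta_yf=f(\cdot+y)-f$ and $T=X(Q)-\sum_iG_i$,
\begin{equation}\label{expand}
f(X(Q))=\sum_{I\subset\{1,\dots,J\}}\Big(\prod_{i\in I}\Delta_{G_i}\Big)f\,(T).
\end{equation}

Suppose first that $|I|\ge J/2$. The corresponding term is $O\big(\prod_{i\in I}\min\{1,|G_i|/L\}\big)$. By repeated use of Proposition \ref{dec}, and by \eqref{layer}, its expectation is $O(\sigma^{-\vv J/2}+\sigma^{-N})$.

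Suppose next that $|I|<J/2$, and take $i\notin I$. The term is a bounded, Lipschitz, $\G$-measurable function of $Y_i$, $T-Y_i$ and $(G_l)_{l\in I}$. Apart from $Y_i$, these are sums over $\{v:\dist(v,U_i)>m\}$. Proposition \ref{dec} lets us replace $T$ by $T-Y_i$ and $f$ by $\int f(\cdot+y)\nu({\rm d}y)$, at cost $O(\sigma^{-N})$. We do so successively for all $i\notin I$. By \eqref{spread} and $f=f*\zeta_L$, the resulting function is uniformly $O((L/\sigma)^{J/2})$.

Inserting both bounds in \eqref{expand} and using \eqref{sig} completes the proof.
\end{proof}

Because $\pi$ is a positive measure, this $L^1$ estimate improves itself to higher moments. From now on, the scales $L$ are powers of two. Let $L_1$ and $L_2$ be the smallest powers of two with $L_1\ge\sqrt\rho$ and $L_2\ge\rho$. Define a random probability density, and a probability measure on $\Omega\times\R^k$, by
\[
w=\pi*\kappa_{L_1},\qquad \tilde\P({\rm d}\omega,{\rm d}y)=\P({\rm d}\omega)\,w(\omega,y)\dd y .
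\]

Let $\K$ be the class of Borel functions $g:\R^k\to[0,1]$ such that
\[
\int_{B(y,s)}g(x)\dd x\le s^{k-1},\qquad y\in\R^k,\ s\ge1 .
\]
This class is stable under reflection and under convolution with probability densities. Summation over dyadic annuli gives $\|g*\kappa_L\|_\infty\lesssim1/L$ for $g\in\K$ and $L\ge1$.

We call a positive finite measure $\mu$ on the closed unit ball \emph{admissible} if $\hat\mu\in\K$. Such a measure has mass at most one, and $\hat\mu$ is even and $1$-Lipschitz.

\begin{proposition}\label{improve}
The following bounds hold uniformly in $Q$.
\begin{enumerate}
\item[(1)] For $1\le L\le L_1$, we have $\|(\pi*\kappa_L)/w\|_{L^q(\tilde\P)}\lesssim1$.
\item[(2)] There is a random variable $\Xi\ge1$ with $\E\Xi^q\lesssim1$ such that $\|w\|_\infty\le\Xi\rho^{-k}$, and $\|g*w\|_\infty\le\Xi\rho^{-1}$ for all $g\in\K$.
\item[(3)] For every admissible $\mu$, we have $\E\int|\hat\pi|^2\dd\mu\lesssim\rho^{-1}$.
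\end{enumerate}
\end{proposition}

\begin{proof}
(1) For $1\le L'\le L_1$ put $e_{L'}=|\pi*(\varphi_{L'}-\varphi_{L_1})|*\kappa_{L'}$. Then $e_{L_1}=0$. Summing Proposition \ref{hole} over the scales in $[L',L_1)$, which are smaller than $\sqrt\rho$, gives $\E\|e_{L'}\|_1\lesssim(L')^{-N}$. Moreover, \eqref{ker} gives $\pi*\kappa_{L'}\lesssim w+e_{L'}$.

Let $\lambda\ge1$ be a power of two, and take $L'=\min\{\lambda L,L_1\}$. By \eqref{ker} again, $\pi*\kappa_L\le C_1\lambda^k(w+e_{L'})$ for a constant $C_1$. Therefore
\[
\tilde\P\big(\pi*\kappa_L>2C_1\lambda^kw\big)\le\tilde\P(e_{L'}>w)\le\E\|e_{L'}\|_1\lesssim\lambda^{-N}.
\]
It suffices to take $N>kq$.

(2) Write $w=\sum_{L_1\le L\le L_2}w_L$, where
\[
w_L=\kappa_{L_1}*\pi*\eta_L\quad(L<L_2),\qquad w_{L_2}=\kappa_{L_1}*\pi*\varphi_{L_2}.
\]
Put $\epsilon_L=\|\pi*\eta_L\|_1$ for $L<L_2$, and $\epsilon_{L_2}=1$. Using $\eta_L=\eta_L*\zeta_L$, \eqref{ker} and Proposition \ref{hole}, we get, for $g\in\K$,
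\begin{equation}\label{wL}
\begin{gathered}
|w_L|\lesssim\pi*\kappa_L,\qquad \|w_L\|_\infty\lesssim\epsilon_LL^{-k},\qquad \|g*|w_L|\|_\infty\lesssim\epsilon_LL^{-1},\\
\epsilon_L\lesssim1,\qquad \E\epsilon_L\lesssim(L/\rho)^N.
\end{gathered}
\end{equation}
Let $\Xi$ be a large multiple of $\sum_L(2\rho/L)^k\epsilon_L$. Since $(\E\epsilon_L^q)^{1/q}\lesssim(L/\rho)^{N/q}$, it has the required properties when $N>kq$.

(3) Put $g=\hat\mu$ and $h=(\pi*\kappa)/w$. As $\hat\varphi=1$ on the support of $\mu$,
\begin{align*}
\int|\hat\pi|^2\dd\mu&=\iint g(x-y)\,(\pi*\varphi)(x)\,(\pi*\varphi)(y)\dd x\dd y\\
&\lesssim\iint g(x-y)\big(h(x)^2+h(y)^2\big)w(x)w(y)\dd x\dd y\lesssim\frac\Xi\rho\int h^2w\dd x .
\end{align*}
Take expectations, and use (1), (2) and the Cauchy--Schwarz inequality under $\tilde\P$.
\end{proof}

\subsection{Iterated differences of the window}

Extend $X$ linearly to simple functions with bounded support. Suppose that $f$ is a signed sum of $J$ indicators of bounded Borel sets, and that $f=1$ on a cube made of $(4r)^d$ cells. This cube contains a cube $Q$ of $(3r)^d$ cells on which
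\[
f_u:=f(\cdot-u)=1\qquad\text{for all }u\in\{0,\dots,r-1\}^d.
\]
We write $\Av_u$ for the average over these $u$, and use the notation of the previous subsection for $Q$.

Put $\xi_u=\E[X(f_u\I_{Q^c})\,|\,\G]$. For each cell $\square_v$ outside $Q$, apply \eqref{loc} with radius $\dist(v,Q^\circ)/2$. The resulting approximation is $\G$-measurable, and a conditional expectation is a best $L^1$ approximation up to a factor two. Hence, for $a\ge2d$,
\begin{equation}\label{xi}
\E|X(f_u)-X(Q)-\xi_u|\lesssim Jr^{d-a}\le J\rho^{-2}.
\end{equation}
By stationarity, all the $X(f_u)$ have the same law. So, for bounded Lipschitz $h$,
\begin{equation}\label{slide}
\E h(X(f))=\E\int\Av_uh(\xi_u+y)\,\pi({\rm d}y)+O\big(J\rho^{-2}\,{\rm Lip}(h)\big).
\end{equation}
The constants in \eqref{xi} and \eqref{slide} do not depend on $J$. We shall also use the elementary bound
\begin{equation}\label{energy}
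\Av_{u,u'}(1+|u-u'|)^{-d/2}\lesssim\rho^{-1}.
\end{equation}

The next proposition is the heart of the proof.

\begin{proposition}\label{iter}
For every admissible $\mu$, all $n\ge1$ and all $v\in\Z^d$ with $|v|\le n$,
\[
\E\,\hat\mu\big(X(nD)-X(nD+v)\big)\lesssim(1+|v|)^{-d/2}.
\]
\end{proposition}

\begin{proof}
Fix $n$ and $\mu$. For ${\bf v}=(v_1,\dots,v_j)\in(\Z^d)^j$ define
\[
f^{\bf v}=\sum_{\omega\in\{0,1\}^j}(-1)^{\omega_1+\dots+\omega_j}\,\I_{nD+\omega_1v_1+\dots+\omega_jv_j},
\]
and put
\[
I({\bf v})=\int\big|\E\e^{it\cdot X(f^{\bf v})}\big|\,\mu({\rm d}t),\qquad s({\bf v})=\min\{n,|v_1|,\dots,|v_j|\}.
\]
Let $M_j\ge1$ be the least constant such that $I({\bf v})\le M_j(1+s({\bf v}))^{-d/2}$ on $(\Z^d)^j$. Since $I\le1$, we have $M_j\le(1+n)^{d/2}$ for every $j$.

We claim that there is $C_2\ge1$, independent of $n$, $\mu$ and $j$, such that
\begin{equation}\label{rec}
M_j\le C_2^{\,j}M_{j+1}^{1/2},\qquad j\ge1 .
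\end{equation}
Granting this, and using $\sum_{j\ge1}j2^{1-j}=4$, we obtain
\[
M_1\le C_2^4\,M_{j+1}^{2^{-j}}\le C_2^4\,(1+n)^{d2^{-j-1}}.
\]
Letting $j\to\infty$ gives $M_1\le C_2^4$, which proves the proposition.

To prove \eqref{rec}, fix ${\bf v}$ and write $s=s({\bf v})$. We first show that, if $s>0$, then $f^{\bf v}$ is identically $1$ or identically $-1$ on a ball of radius comparable to $s/j$.

A uniformly distributed unit vector $e\in\R^d$ satisfies $|e\cdot v_i|<\theta s$ with probability $O(\theta)$. By a union bound, some $e$ satisfies $|e\cdot v_i|\ge cs/j$ for all $i$, where $c=c(d)\in(0,1]$. Let $D'$ be the translate of $nD$ obtained by taking $\omega_i=1$ exactly when $e\cdot v_i>0$, and put $z=\sup_{x\in D'}e\cdot x$. The translates corresponding to all other $\omega$ lie in the half-space $\{x:e\cdot x\le z-cs/j\}$. Choose $x\in D'$ with $e\cdot x>z-cs/(2j)$. The ball $B(x,cs/(2j))$ meets none of the other translates. By $({\bf H}_D)$, its intersection with $D'$ contains a ball of radius $c_Dcs/(2j)$, as required.

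Let $r=\lfloor c's/j\rfloor$, where $c'=c'(d,D)\in(0,1]$ is small. If $r=0$, then $(1+s)^{d/2}I({\bf v})\lesssim j^{d/2}$, which is all we need. If $r\ge1$, one of the functions $f=\pm f^{\bf v}$ equals $1$ on a cube made of $(4r)^d$ cells.

Put $F(t)=\Av_u\e^{it\cdot\xi_u}$. By \eqref{slide} and \eqref{xi}, for $|t|\le1$,
\begin{align*}
\E\e^{it\cdot X(f)}&=\E\big[\hat\pi(t)F(t)\big]+O(2^j\rho^{-2}),\\
\E|F(t)|^2&=\Av_{u,u'}\E\e^{it\cdot X(f_u-f_{u'})}+O(2^j\rho^{-2}).
\end{align*}
Up to a sign and a lattice translation, $f_u-f_{u'}$ equals $f^{({\bf v},u'-u)}$. Moreover $s({\bf v},u'-u)=|u'-u|$, because $r\le s$. So \eqref{energy} gives
\[
\E\int|F|^2\dd\mu\lesssim\rho^{-1}(M_{j+1}+2^j).
\]
By the Cauchy--Schwarz inequality and Proposition \ref{improve}(3),
\[
I({\bf v})\lesssim\Big(\E\int|\hat\pi|^2\dd\mu\Big)^{1/2}\Big(\E\int|F|^2\dd\mu\Big)^{1/2}+2^j\rho^{-2}
\lesssim\rho^{-1}\big(M_{j+1}^{1/2}+2^j\big).
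\]
Since $(1+s)^{d/2}\lesssim j^{d/2}\rho$ and $M_{j+1}\ge1$, this proves \eqref{rec}.
\end{proof}

From now on $n$ is large, $f=\I_{nD}$, and $r=\lfloor cn\rfloor$ for a small constant $c>0$. Thus $\rho\asymp R$. The objects $Q$, $\pi$, $w$, $L_1$ and $\xi_u$ refer to this choice. We can now control a prescribed location.

\begin{proposition}\label{local}
Let $g\in\K$ and $H(y)=\Av_u(g*\kappa)(\xi_u+y)$. If $1\le L\le L_1$ and $\psi$ is a Borel function with $|\psi|\le\kappa_L$, then
\[
\E\int H\,|\pi*\psi|\dd y\lesssim R^{-1}\big(\E\|\pi*\psi\|_1\big)^{1/(12k+12)}.
\]
\end{proposition}

\begin{proof}
Let $q=6k+6$, with conjugate exponent $q'$, and put $h=|\pi*\psi|/w$. The left side equals $\tilde\E[Hh]$. By Proposition \ref{improve}(1),
\[
\tilde\E h^q\le(\tilde\E h)^{1/2}(\tilde\E h^{2q-1})^{1/2}\lesssim(\E\|\pi*\psi\|_1)^{1/2}.
\]
By H\"older's inequality, it remains to prove that $\|H\|_{L^{q'}(\tilde\P)}\lesssim R^{-1}$.

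Write $g=\sum_Mg_M$ over $M=1,2,4,\dots$, where $g_1=g\I_{\{|x|<R\}}$ and $g_M=g\I_{\{MR/2\le|x|<MR\}}$ for $M\ge2$. Put $b_M=g_M*\kappa$ and $H_M(y)=\Av_ub_M(\xi_u+y)$, discarding the terms with $b_M=0$. We estimate $H_M$ in two norms.

First, $\|b_M\|_1\le(MR)^{k-1}$. The function
\[
x\mapsto\|b_M\|_1^{-1}\int b_M(x+y)b_M(y)\dd y
\]
belongs to $\K$. It equals $\hat\mu$, where $\mu$ is a positive multiple of $|\hat b_M(t)|^2\dd t$. Thus $\mu$ is admissible. By \eqref{xi}, stationarity, Proposition \ref{iter} and \eqref{energy},
\[
\E\int H_M^2\dd y=\|b_M\|_1\Av_{u,u'}\E\hat\mu(\xi_u-\xi_{u'})\lesssim M^{k-1}R^{k-2}.
\]
Proposition \ref{improve}(2) now gives $\tilde\E[H_M^2/\Xi]\lesssim M^{k-1}R^{-2}$. Since $\E\Xi^3\lesssim1$, H\"older's inequality yields
\begin{equation}\label{H32}
\|H_M\|_{L^{3/2}(\tilde\P)}\lesssim M^{k/2}R^{-1}.
\end{equation}

Second, we bound $\tilde\E H_M$ using $w=\sum_{L'}w_{L'}$, where $L_1\le L'\le L_2$. By \eqref{wL},
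\[
\E\int H_M|w_{L'}|\dd y\lesssim\min\Big\{\frac1{L'}\Big(\frac{L'}R\Big)^4,\ \Av_u\E\,(g_M*\kappa_{L'})\big(\xi_u+X(Q)\big)\Big\}.
\]
We have $g_M*\kappa_{L'}\lesssim1/L'$ everywhere. If $M\ge2$ and $|x|\le MR/4$, summation over dyadic annuli gives
\[
(g_M*\kappa_{L'})(x)\lesssim(L')^2(MR)^{-3}\lesssim1/(L'M).
\]
Also $\P(|\xi_u+X(Q)|>MR/4)\lesssim1/M$, by \eqref{xi} and Markov's inequality. So the second entry of the minimum is $O(1/(L'M))$. Bounding the minimum by the geometric mean and summing over $L'$, we obtain
\begin{equation}\label{H1}
\|H_M\|_{L^1(\tilde\P)}\lesssim M^{-1/2}R^{-1}.
\end{equation}

With $\theta=1/(2k+2)$ we have $1/q'=(1-\theta)+2\theta/3$. Interpolation between \eqref{H1} and \eqref{H32} gives $\|H_M\|_{L^{q'}(\tilde\P)}\lesssim M^{-1/4}R^{-1}$, which is summable over the powers of two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
We may assume that $n$ is large and that $A$ is neither empty nor $\R^k$. Put
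\[
g(x)=c\,(1+\dist(x,\partial A))^{-2}.
\]
Each positive level set of $\dist(\cdot,\partial A)$ is contained in the boundaries of two convex sets, an outer and an inner parallel body of $A$. The part of a convex surface inside a ball has area at most that of the sphere. So the coarea formula shows that $g\in\K$, if $c=c(k)$ is small.

The function $g$ varies by a bounded factor on unit balls, whence $g\lesssim g*\kappa\lesssim g*\kappa*\kappa$. Since $\I_A$ is constant on the open ball $B(x,\dist(x,\partial A))$,
\begin{equation}\label{dom}
|\I_A-\I_A*\varphi|\lesssim g,\qquad |\I_A*\zeta_L|\lesssim L^2g\quad(L\ge1).
\end{equation}

Let $L_0$ be the smallest power of two with $L_0\ge R^{1-\gamma}$. Then $L_1<L_0$, and
\[
\I_A-\I_A*\varphi_{L_0}=(\I_A-\I_A*\varphi)+\sum_{1\le L<L_0}\I_A*\eta_L .
\]
We bound the expectation of each term at $S_n$.

For the first term, use \eqref{dom}, then \eqref{slide}, then Proposition \ref{local} with $\psi=\kappa$:
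\[
\E|\I_A-\I_A*\varphi|(S_n)\lesssim\E(g*\kappa*\kappa)(S_n)\lesssim\E\int H\,(\pi*\kappa)\dd y+R^{-2}\lesssim R^{-1}.
\]

For $1\le L\le L_1$, write $\I_A*\eta_L=(\I_A*\zeta_L)*\eta_L$. This function has Lipschitz constant $O(1/L)$. By \eqref{slide}, \eqref{dom}, Proposition \ref{local}, and Proposition \ref{hole} with $N=36k+36$,
\[
|\E(\I_A*\eta_L)(S_n)|\lesssim L^2\,\E\int H\,|\pi*\eta_L|\dd y+\frac1{R^2L}\lesssim\frac1{RL}.
\]

There are $O(\log R)$ scales with $L_1<L<L_0$, and they satisfy $\sqrt R\lesssim L\le R^{1-\gamma}$. For these, \eqref{slide} and Proposition \ref{hole} with $N\ge2/\gamma$ give
\[
|\E(\I_A*\eta_L)(S_n)|\lesssim\E\|\pi*\eta_L\|_1+R^{-2}\lesssim R^{-2}.
\]

Summing these bounds, and then applying Proposition \ref{smooth}, we find
\[
\P(S_n\in A)=\E(\I_A*\varphi_{L_0})(S_n)+O(R^{-1})=\E(\I_A*\varphi_{L_0})(Z_n)+O(R^{-1}).
\]
Finally, let $\phi$ be the density of $Z_n$. All moments of $\varphi$ of positive order vanish, so Taylor's formula gives
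\[
\|\phi-\phi*\varphi_{L_0}\|_1\lesssim L_0^N\|\nabla^N\phi\|_1\lesssim(L_0/R)^N\lesssim R^{-1}
\]
for an integer $N\ge1/\gamma$. Hence $\P(S_n\in A)=\P(Z_n\in A)+O(R^{-1})$, uniformly in $A$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{sec3}

For finite $U\subset\Z^d$ put $\pi_U(y)=\P(T_U=y\,|\,\F_{U^c})$. We first show that these conditional laws are asymptotically invariant under translation. The statement is a spatial analogue of Berbee's loss of memory for random walks with stationary increments \cite{Berb}, and the proof is of Hewitt--Savage type.

\begin{proposition}\label{flat}
Under the assumptions of Theorem \ref{thm2}, if $U_r$ is a lattice cube of side $r$, then
\[
\delta_r:=\E\sum_{y\in\Z}|\pi_{U_r}(y)-\pi_{U_r}(y-1)|\longrightarrow0\qquad(r\to\infty).
\]
\end{proposition}

\begin{proof}
By stationarity we may assume that $U_r\uparrow\Z^d$. Let $s_r(y)$ be the sign of $\pi_{U_r}(y)-\pi_{U_r}(y-1)$, and put $h_r(y)=s_r(y+T_{U_r})$. Then
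\[
\delta_r=\E[h_r(0)-h_r(1)].
\]
Moreover, $h_r(y-T_U)$ is $\F_{U^c}$-measurable whenever $U\subset U_r$.

Every subsequence has a further subsequence along which $h_r(y)\to h(y)$ weakly in $L^2(\F_{\Z^d})$, for all $y\in\Z$. It suffices to show that $h(0)=h(1)$ for each such limit. Decomposing according to the value of $T_U$, and using $|h_r|\le1$, we see that $h_r(y-T_U)\to h(y-T_U)$ weakly. So $h^U(y):=h(y-T_U)$ is $\F_{U^c}$-measurable for every finite $U$.

For $x,y\in\Z$ and any integrable $\F_{U^c}$-measurable $\chi$, the triangle inequality gives
\begin{align*}
\E\big[|h(y+x)-h(y)|\,\pi_U(T_U+x)\big]
&=\E\sum_z\pi_U(z)\pi_U(z+x)\,\big|h^U(y+z+x)-h^U(y+z)\big|\\
&\le2\,\E|h(y)-\chi| .
\end{align*}
Let $\chi$ depend on finitely many coordinates, replace $U$ by $U+u$, and let $|u|\to\infty$. The variables $\pi_{U+u}(T_{U+u}+x)$ are shifts of one bounded variable. By \eqref{mix} and approximation by local functions, the left side tends to
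\[
\E|h(y+x)-h(y)|\cdot\E\pi_U(T_U+x).
\]
Since $\chi$ can be arbitrarily close to $h(y)$ in $L^1$, this product is zero.

Thus $h$ is invariant under the group generated by those $x$ for which $\E\pi_U(T_U+x)>0$ for some $U$. If this group were contained in $q\Z$ with $q\ge2$, every $\pi_U$ would almost surely be carried by a single residue class modulo $q$. That contradicts $({\bf A})$. So the group is $\Z$, and $h(0)=h(1)$.
\end{proof}

We now combine an estimate of differences with the integral theorem, as in \cite{RR}.

\begin{proof}[Proof of Theorem \ref{thm2}]
We use the notation of Proposition \ref{local}. In the present setting $X(nD+u)=X(Q)+\xi_u$ exactly, and $\pi$ is a random translate of $\pi_{Q^\circ}$.

Put $\psi=\I_{[0,1)}-\I_{[1,2)}$, so that $|\psi|\lesssim\kappa$ and $\E\|\pi*\psi\|_1=\delta_r$. For $x\in\Z$ let $g=\I_{[x-m_n,\,x-m_n+1)}$. Then $g\in\K$ and $g\lesssim g*\kappa$. By stationarity,
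\[
\P(T_n=x)-\P(T_n=x-1)=\E\int\Av_ug(\xi_u+y)\,(\pi*\psi)(y)\dd y .
\]
Propositions \ref{local} and \ref{flat} show that this is $o(R^{-1})$, uniformly in $x$.

For each fixed integer $\ell\ge1$ we therefore have, uniformly in $x$,
\begin{align*}
\P(T_n=x)&=\frac1\ell\,\P(x\le T_n<x+\ell)+o(R^{-1})\\
&=\frac{\e^{-(x-m_n)^2/(2\sigma_n^2)}}{\sqrt{2\pi}\,\sigma_n}+O\Big(\frac1{\ell R}\Big)+o(R^{-1}).
\end{align*}
The second line follows from Theorem \ref{thm1}, and the constant in $O(\cdot)$ does not depend on $\ell$. Since $\sigma_n\asymp R$, it remains to let $n\to\infty$ and then $\ell\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm3}}\label{sec4}

Let $\F_u=\sigma(W^u)$. To verify \eqref{loc}, we remove the irregular drift by Zvonkin's transformation \cite{Zv}.

\begin{proposition}\label{picard}
Under $({\bf H}_b)$, the system \eqref{SDE} has a unique strong solution, and it is stationary in $u$. For each $t>0$ there is $C_t$ such that, for every integer $m\ge1$, some $\F_{\{v:|v-u|\le m\}}$-measurable variable $Y^{u,m}_t$ satisfies
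\[
\E|Y^u_t-Y^{u,m}_t|^2\le C_t^m/m!\,.
\]
\end{proposition}

\begin{proof}
The resolvent $(\lambda-\frac12\partial^2)^{-1}$ has kernel $(2\lambda)^{-1/2}\e^{-\sqrt{2\lambda}|x|}$, whose derivative has $L^1$ norm $\sqrt{2/\lambda}$. For large $\lambda$, the contraction principle therefore gives $\chi\in W^{2,\infty}(\R)$ with
\[
\lambda\chi-\tfrac12\chi''=b_0(1+\chi')\quad\text{a.e.},\qquad \sup|\chi'|\le\tfrac12 .
\]
The map $\Psi(y)=y+\chi(y)$ and its inverse have bounded Lipschitz derivatives. By the It\^o--Tanaka and occupation formulas, \eqref{SDE} is equivalent to the following system for $V^u=\Psi(Y^u)$:
\[
{\rm d}V^u_t=\Big(\lambda\chi(Y^u_t)+\Psi'(Y^u_t)\,b_1\big((Y^{u+v}_t)_{|v|\le1}\big)\Big)\dd t+\Psi'(Y^u_t)\dd W^u_t .
\]
Its coefficients are bounded Lipschitz functions of $(V^{u+v}_t)_{|v|\le1}$.

Picard iteration and Gronwall's inequality, applied to the supremum over $u$ of second moments, give existence and uniqueness. They also show that the iterates $V^{u,m}$, started from the constant $\Psi(y_0)$, satisfy
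\[
\sup_u\E|V^u_t-V^{u,m}_t|^2\le C_t^m/m!\,.
\]
The iterate $V^{u,m}$ depends only on the $W^v$ with $|v-u|\le m$, and the construction commutes with lattice shifts. Take $Y^{u,m}=\Psi^{-1}(V^{u,m})$ and enlarge $C_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
The $\F_u$ are independent and $f$ is bounded, so only the second bound in \eqref{loc} needs proof. For this we may assume that $f$ is scalar, bounded and nondecreasing.

Each $Y^u$ is a Brownian motion with a bounded adapted drift. Girsanov's theorem and the Cauchy--Schwarz inequality give
\[
\sup_x\P(|Y^u_t-x|\le\vv)\le C\vv^{1/2}.
\]
Integrating against the Stieltjes measure of $f$, we get $\E[f(Y^u_t+\vv)-f(Y^u_t-\vv)]\le C\vv^{1/2}$. Therefore, by Proposition \ref{picard} and Chebyshev's inequality,
\[
\E|f(Y^u_t)-f(Y^{u,m}_t)|\le C\vv^{1/2}+C\vv^{-2}C_t^m/m!\,.
\]
With $\vv=\e^{-m}$ this decays exponentially in $m$. Replacing $f(Y^{u,m}_t)$ by the conditional expectation in \eqref{loc} costs at most a factor two. Hence $({\bf H}_X)$ holds for every $a$, and Theorem \ref{thm1} applies.
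\end{proof}

\end{document}
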